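\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\FF}{\mathbb F}
\newcommand{\rr}{\mathfrak r}
\newcommand{\ind}[1]{\langle #1\rangle}

\begin{document}
\title{Indecomposable subquotients and accessibility in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an indecomposable module of length $n$ over a finite dimensional algebra over an algebraically closed field of characteristic $p$. We show that $M$ has a nested sequence of indecomposable subquotients in which every length $m\le n$ not divisible by $p$ occurs. If the quiver of the algebra has no loops, as for incidence algebras and their deformations, each term can be taken to be a submodule or a quotient of the preceding one. This is the accessibility conjecture of Bongartz and Ringel, up to the omission of lengths divisible by $p$; whether such an omission is ever necessary is left open. The proof counts submodules over finite fields. At a length divisible by $p$, wild monodromy contributes an error term which can be nonzero, and the main point is that the descent through indecomposable modules continues past it. We also prove that indecomposable distributive modules of finite length are accessible over every ring, which answers a question of Iovanov and Koffi.
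\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

A finite connected graph with at least two vertices has a vertex whose removal leaves it connected. The corresponding problem for modules was posed by Ringel \cite{R3}: does an indecomposable module of length $n\ge2$ over a finite dimensional algebra over an algebraically closed field have an indecomposable submodule or quotient of length $n-1$? A module is called \emph{accessible} if it is simple, or if it is indecomposable and has an accessible submodule or quotient of length one less. So the problem is whether every indecomposable module is accessible.

Bongartz proved this for representation-finite algebras \cite{B1} and for tame concealed algebras \cite{B2}. For arbitrary algebras he showed by covering theory that the lengths of the indecomposable modules have no gaps, while expressing doubt about accessibility \cite{B3}. Ringel \cite{R3} showed that each of these lengths is attained by some accessible module. Neither result relates the shorter modules to a given longer one. Iovanov and Koffi \cite{IK} stated the positive answer as a conjecture and proved it for thin modules, by reducing to incidence algebras and removing a point from a connected poset. Some hypothesis on the field is needed, since there is a counterexample over $\FF_2$ \cite[Remark 3]{R3}.

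Our goal is to descend from an arbitrary indecomposable module to a simple one through indecomposable modules, in positive characteristic. We do not obtain the full conjecture there. We isolate one obstruction, which occurs only at lengths divisible by the characteristic, and prove that it can delay the descent by one step at most.

The paper is organized as follows. Section \ref{s.dist} treats distributive modules. Section \ref{s.count} contains the identities over finite fields which are the main tool. In Section \ref{s.mon} we pass to the algebraic closure and identify the obstruction. The main results are proved in Section \ref{s.proof}, which ends with some questions.

\subsection{The results}

Let $k$ be an algebraically closed field of characteristic $p\geq0$, and let $A$ be a finite dimensional $k$-algebra. Our main result is the following.

\begin{theorem}\label{t.main}
Let $M$ be an indecomposable $A$-module of length $n$. There is a sequence of indecomposable modules $M=M_0,M_1,\dots,M_t$, each a proper subquotient of the preceding one, in which every length $1\le m\le n$ not divisible by $p$ occurs. If the quiver of $A$ has no loops, each $M_{i+1}$ can be chosen to be a submodule or a quotient of $M_i$.
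\end{theorem}

For $p=0$ no length is omitted, and the theorem says that $M$ is accessible. For $p>0$, it is not enough to produce a step from length $n$ to length $n-1$ when $p\nmid n-1$, since such a descent stops at the first multiple of $p$. Parts (2) and (3) of the next theorem are what carry it further.

For $p>0$, call a module \emph{balanced} if it is a direct sum of $p^r$ indecomposable modules, $r\ge0$, having the same dimension vector, isomorphic tops and isomorphic socles. A balanced module whose length is prime to $p$ is indecomposable.

\begin{theorem}\label{t.step}
Let $M$ be an indecomposable $A$-module of length $n\ge2$ which has no indecomposable submodule or quotient of length $n-1$. Then $p>0$, and the following hold.
\begin{enumerate}
\item Some submodule or quotient of length $n-1$ is balanced. In particular $p\mid n-1$, and the dimension vector of $M$ is congruent modulo $p$ to that of a unique simple module $S$.
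\item $M$ has an indecomposable subquotient of length $n-2$.
\item If $\Ext^1_A(S,S)=0$, then $M$ has an indecomposable submodule or quotient of length $n-2$.
\end{enumerate}
\end{theorem}

The proof takes place over finite fields $\FF_q$, modulo a prime dividing $q-1$. The use of the scalars on a direct summand to discard decomposable modules in such counts goes back to the Lie algebras of Ringel \cite{R1} and Riedtmann \cite{Rd}; see also \cite{J}. We apply it to the M\"obius transform of a module over its lattice of submodules, and compare the result with the class of modules generated by $M$.

The obstruction is that a module which is indecomposable over $\FF_q$ may split over $\overline{\FF}_q$. A fixed point formula of Deligne and Lusztig \cite{DL} shows that such modules contribute nothing unless they are balanced. Balanced ones can contribute (Example \ref{e.wild}). To get past them, we add them to $M$ as a correction term, and show that this does not change the invariant which yields the contradiction.

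\subsection{Applications}\leavevmode

\medskip
\noindent\emph{1. Incidence algebras.} Incidence algebras of finite posets and their deformations in the sense of \cite{IK} have acyclic quivers. Thus every indecomposable module over such an algebra, thin or not, is obtained from a simple one through indecomposable modules, by successive extensions from above or below with modules of length at most two. Length two is used only to step over a multiple of $p$.

\medskip
\noindent\emph{2. Large modules.} An $A$-module which is not a direct sum of copies of finitely many finite dimensional modules has indecomposable subquotients of every length not divisible by $p$ (Corollary \ref{c.large}).

\medskip
\noindent\emph{3. Distributive modules.} Question 7 of \cite{IK} asks for accessibility at least for distributive modules; it is proved there for acyclic pointed algebras. Here no counting is needed, and a direct argument gives the result over every ring (Theorem \ref{t.dist}).

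\subsection{Notations and conventions}

Modules have finite length unless stated otherwise. We write $|N|$ for the length of $N$ and $s(N)$ for the length of its socle. A \emph{maximal quotient} is a quotient by a simple submodule, and a module is \emph{local} if its top is simple. If $N$ is indecomposable and not simple, then $\soc N\subseteq\rad N$, so every maximal submodule of $N$ has the same socle as $N$. From Section \ref{s.count} on, algebras are finite dimensional and pointed, meaning that their simple modules are one dimensional. Over $k$ this is no restriction, by Morita equivalence. A variety is a separated scheme of finite type over a field.

\section{Distributive modules}\label{s.dist}

A semisimple module is \emph{squarefree} if its simple summands are pairwise non-isomorphic. The following argument imitates the choice of an end block in a graph. For thin modules over arbitrary rings and their posets, see also \cite{Be}.

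\begin{theorem}\label{t.dist}
Let $M$ be an indecomposable module of length $n\ge2$ over any ring, with squarefree top and squarefree socle. Then $M$ has an indecomposable submodule or quotient of length $n-1$. Consequently, every indecomposable distributive module of finite length is accessible.
\end{theorem}

\begin{proof}
Assume that all maximal submodules and maximal quotients decompose. Among their nonzero direct summands choose one, $Y$, of least length. The argument below is valid in any abelian length category, so by duality we may assume that $K=X\oplus Y$ is a maximal submodule.

Let $T\subseteq Y$ be simple. The module $M/T$ is decomposable and has squarefree top. In a decomposition into indecomposables, at most one summand maps onto $M/K$. So there is an indecomposable summand $Z$ of $M/T$ contained in $K/T=X\oplus Y/T$. The projection $M/T\to Z$ expresses the identity of $Z$ as a sum of two maps
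\[
Z\to X\to Z,\qquad Z\to Y/T\to Z .
\]
The first factors through $M$. It is not invertible, since $Z$ is not a summand of $M$. As $\End(Z)$ is local, the second is invertible. Hence $|Z|<|Y|$, a contradiction.

Subquotients of a distributive module are distributive, and $S\oplus S$ is not distributive for $S$ simple (cf.\ \cite{C}). The last assertion follows by induction.
\end{proof}

\section{Counting submodules over a finite field}\label{s.count}

In this section $A$ is a pointed algebra over $F=\FF_q$. We fix $n\ge 2$, and assume that a prime $\ell>n$ divides $q-1$. All modules have length at most $n$, and all counts are taken in $\FF_\ell$.

Let $N=N_1\oplus\dots\oplus N_t$. The group $\mu_\ell^t$ acts on $N$ by multiplying the summands by $\ell$-th roots of unity. A submodule $U$ is stable if and only if it is \emph{split}, that is, $U=\bigoplus_i(U\cap N_i)$. All nontrivial orbits have size divisible by $\ell$. Thus, in a sum over submodules or tuples of submodules of an invariant function with values in an $\FF_\ell$-vector space, only the split terms need be kept. We call this \emph{localization}. For example, a semisimple module of length $t$ has $\binom tj$ submodules of length $j$, modulo $\ell$.

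\subsection*{The M\"obius transform}

Let $G$ be the $\FF_\ell$-vector space with basis the isomorphism classes of indecomposable modules of length at most $n$. Let $[N]\in G$ be the sum of the indecomposable summands of $N$, with multiplicities. Put $\ind N=[N]$ if $N$ is indecomposable, and $\ind N=0$ otherwise. Let $G_t$ and $G_{<t}$ be spanned by the indecomposables $X$ with $s(X)=t$ and $s(X)<t$, respectively.

Let $\mu$ be the M\"obius function of the lattice of submodules. Modulo $\ell$, the number $\mu(U,N)$ is $(-1)^{|N/U|}$ if $N/U$ is semisimple, and $0$ otherwise. Define
\[
a(N)=\sum_{U\subseteq N}\mu(U,N)[U],\qquad\text{so that}\qquad [N]=\sum_{U\subseteq N}a(U).
\]
Define linear operators $a,\Lambda,D,D',\Theta$ on $G$ by their values on an indecomposable $X$: we put $aX=a(X)$ and
\begin{align*}
\Lambda X&=\sum_{T}\bigl([X/T]-[X]\bigr),& DX&=\sum_T\ind{X/T},\\
D'X&=\sum_K\ind K,& \Theta X&=\sum_{\soc X\subseteq U\subseteq X}\ind U .
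\end{align*}
Here $T$ runs over the simple submodules of $X$, and $K$ over the maximal ones.

\begin{lemma}\label{l.a}
\leavevmode
\begin{enumerate}
\item For every module $N$ we have $a(N)=a\ind N$ and $\Lambda[N]=\sum_T([N/T]-[N])$.
\item For $z\in G_t$ we have $(\Lambda+t)az=aDz$.
\item For $z\in G_t$ we have $\Theta z\in G_t$ and $a\Theta z\in z+G_{<t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $N=N_1\oplus N_2$ with both summands nonzero. By localization,
\[
a(N)=\sum_{U_1,U_2}\mu(U_1,N_1)\mu(U_2,N_2)\bigl([U_1]+[U_2]\bigr).
\]
This is zero because $\sum_{U_i}\mu(U_i,N_i)=0$. A split simple submodule lies in $N_1$ or in $N_2$. Hence $\sum_T([N/T]-[N])$ is additive on direct sums, which gives the second formula.

(2) Let $X$ be indecomposable with $s(X)=t$. If $X$ is simple, both sides vanish. Otherwise, every $U$ with $\mu(U,X)\neq0$ contains $\rad X\supseteq\soc X$, and so has the same simple submodules as $X$. Their number is $t$ modulo $\ell$. By (1),
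\[
\Lambda aX=\sum_T\sum_{U\supseteq T}\mu(U,X)\bigl([U/T]-[U]\bigr)=\sum_Ta(X/T)-t\,aX=aDX-t\,aX .
\]

(3) Clearly $\Theta$ preserves $G_t$. For $X$ as above, (1) gives $X=a\sum_{U\subseteq X}\ind U=a(\Theta X+w)$ with $w\in G_{<t}$. The operator $a$ preserves $G_{<t}$, since passing to a summand of a submodule does not enlarge the socle.
\end{proof}

\subsection*{Modules generated by $M$}

Fix an indecomposable module $M$ of length $n$. Let $\tr N$ be the sum of the images of all maps $M\to N$, and call $N$ \emph{$M$-generated} if $\tr N=N$. Let $G^M\subseteq G$ be spanned by the $M$-generated indecomposables. Quotients of $M$-generated modules are $M$-generated, so $\Lambda G^M\subseteq G^M$. The formula
\[
\Phi[N]=|N|-|\tr N|
\]
defines a linear form $\Phi:G\to\FF_\ell$ which vanishes on $G^M$.

Let $\rr$ be the radical of $\End(M)$. Since $\rr$ is nilpotent, $\rr M\ne M$. Since $\End(M)$ is local, $\rr M$ is the largest proper $M$-generated submodule of $M$.

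\begin{lemma}\label{l.phi}
If $M$ is not local, then $\Phi a(M)=-|M/\rr M|$, which is nonzero in $\FF_\ell$. If $X$ is neither local nor $M$-generated, then $\Phi a(X)=0$.
\end{lemma}

\begin{proof}
If the top of $X$ has length $t\ge2$, then
\[
\sum_U\mu(U,X)|U|=\sum_j(-1)^j\binom tj(|X|-j)=0 .
\]
It remains to compute $\sum_U\mu(U,X)|\tr U|=\sum_Yc(Y)|Y|$. Here $Y$ runs over the $M$-generated submodules of $X$, and $c(Y)=\sum_{\tr U=Y}\mu(U,X)$. For such $Y$, the conditions $Y\subseteq\tr U$ and $Y\subseteq U$ are equivalent. Therefore
\[
\sum_{Y'\supseteq Y}c(Y')=\sum_{U\supseteq Y}\mu(U,X)=\delta_{Y,X}.
\]
This triangular system determines $c$. If $X$ is not $M$-generated, its solution is $c=0$. If $X=M$, its solution is $c(M)=1$, $c(\rr M)=-1$, and $c=0$ elsewhere. Finally, $0<|M/\rr M|\le n<\ell$.
\end{proof}

For $1\le t\le n$, let $P_t$ be the coordinate projection of $G$ onto the span of the indecomposables $X$ which are not $M$-generated and have $s(X)<t$. Let $E_t$ be the restriction of $P_t(\Lambda+t)$ to the image of $P_t$. For such $X$,
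\[
E_tX=(t-s(X))X+\text{shorter modules},\qquad 0<t-s(X)<\ell .
\]
Hence $(E_t^{\ell-1}-1)^n=0$. So $E_t$ is invertible, and its inverse is a polynomial in $E_t$ whose coefficients depend only on $\ell$ and $n$. Put
\[
Q_t=E_t^{-1}P_t\,a .
\]

\begin{proposition}\label{p.key}
If $z\in G_t\cap G^M$, then $a\Theta z-Q_tD\Theta z\in G^M$.
\end{proposition}

\begin{proof}
By Lemma \ref{l.a} we have $a\Theta z=z+y$ with $y\in G_{<t}$, and $(\Lambda+t)(z+y)=aD\Theta z$. The element $z+y-P_ty$ lies in $G^M$, which is stable under $\Lambda$ and annihilated by $P_t$. Applying $P_t$ gives $E_t(P_ty)=P_taD\Theta z$. Thus $P_ty=Q_tD\Theta z$, as required.
\end{proof}

\subsection*{Two counting formulas}

Let $\soc^iN$ be the socle series of $N$, and let $\sigma(N)=(\sigma_i(N))_{i\ge1}$ be the sequence of lengths of its layers. For a sequence $\sigma$, put
\[
\Theta_\sigma(N)=\sum_{\substack{\soc N\subseteq U\subseteq N\\ \sigma(U)=\sigma}}\ind U .
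\]
If $N$ is decomposable, then every split submodule containing $\soc N$ is decomposable, so $\Theta_\sigma(N)=0$. Hence $\Theta_\sigma(N)=\Theta_\sigma\ind N$ for a linear operator $\Theta_\sigma$ on $G$, and $\Theta=\sum_\sigma\Theta_\sigma$. Since $\soc^iU=U\cap\soc^iN$, only sequences with $\sigma_i\le\sigma_i(N)$ for all $i$ and $\sigma_1=s(N)$ contribute.

\begin{lemma}\label{l.layers}
Let $\sigma\ne\sigma(N)$ be such a sequence. Let $i$ be the largest index with $\sigma_i<\sigma_i(N)$, and put $j=\sigma_i(N)-\sigma_i$. Then
\[
\Theta_\sigma\ind N=\frac1j\sum_{K}\Theta_\sigma\ind K ,
\]
where $K$ runs over the maximal submodules of $N$ containing $\soc^{i-1}N$.
\end{lemma}

\begin{proof}
We have $i\geq 2$, so these $K$ have the same socle as $N$. Let $U\subseteq N$ have $\sigma(U)=\sigma$. The choice of $i$ gives $U+\soc^iN=N$. So $N/(U+\soc^{i-1}N)$ is semisimple, and its length is $\sum_{h\ge i}(\sigma_h(N)-\sigma_h)=j$. Thus $U$ lies in $j$ of the submodules $K$, modulo $\ell$.
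\end{proof}

\begin{lemma}\label{l.comm}
If $n\geq 3$, then
\[
DD'\ind M-D'D\ind M=\sum_{(R,K)}\ind{M/R}-\sum_{(X,T)}\ind X .
\]
The first sum runs over pairs of submodules of $M$ with $|R|=2$, $|K|=n-1$ and $R+K=M$. The second runs over pairs with $|X|=n-2$, $|T|=1$ and $X\cap T=0$.
\end{lemma}

\begin{proof}
Consider $\Sigma=\sum\ind{K/T}$, taken over all $T\subseteq K\subseteq M$ with $T$ simple and $K$ maximal. The indecomposable $K$ contribute $DD'\ind M$.

Let $K=K_1\oplus K_2$ be a nontrivial decomposition. By localization, $\sum_T\ind{K/T}$ is the sum of $\ind{K_1}$, if $K_2$ is simple, and $\ind{K_2}$, if $K_1$ is simple. The sum of $\ind X$ over all decompositions $K=X\oplus T$ with $T$ simple localizes to the same element. Hence $\Sigma=DD'\ind M+\sum_{(X,T)}\ind X$. Grouping the terms by $T$ instead, the dual argument gives $\Sigma=D'D\ind M+\sum_{(R,K)}\ind{M/R}$.
\end{proof}

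\section{Families of modules and their monodromy}\label{s.mon}

Now let $k=\overline{\FF}_p$, let $A$ be a pointed $k$-algebra, and let $M$ be indecomposable of length $n$. Choose a prime $\ell>n$ different from $p$. Choose a finite field $F_0\subset k$ containing the $\ell$-th roots of unity, over which $A$ is defined as a pointed algebra and $M$ is defined. The letter $F$ will denote finite fields with $F_0\subseteq F\subset k$. A statement holds \emph{for large $F$} if it holds for all $F$ containing some fixed finite field. Section \ref{s.count} applies over each $F$, and we write $G(F)$ for the resulting space.

\subsection*{Counting functions}

Let $\Rep_d$ be the $F_0$-variety of module structures on a vector space of dimension $d$.

\begin{definition}
A \emph{counting function} $f$ assigns an element of $\FF_\ell$ to each isomorphism class of modules of length at most $n$ over each $F$, subject to the following condition. For each $d\le n$ there are finitely many morphisms of $F_0$-varieties $Y_i\to\Rep_d$ and constants $c_i\in\FF_\ell$ such that
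\[
f(x)=\sum_ic_i\,\#Y_{i,x}(F)\qquad\text{for all $F$ and all $x\in\Rep_d(F)$}.
\]
We regard $f$ as a linear form on each $G(F)$ through its values on indecomposables.
\end{definition}

\begin{lemma}\label{l.count}
If $f$ is a counting function, so are $N\mapsto f\ind N$ and $N\mapsto f[N]$. The form $\Phi$ is given by a counting function, and so is the composite of $f$ with any of $a,\Lambda,D,D',\Theta_\sigma,P_t,E_t^{-1}P_t,Q_t$.
\end{lemma}

\begin{proof}
Counting functions form a ring, by taking fibre products. This ring contains the functions of constructible invariants which are unchanged by field extension, such as $\sigma(N)$ and $|\tr N|$. It is closed under the operations
\[
N\mapsto\sum_{U\subseteq N}f(U)g(N/U),\qquad N\mapsto\sum_{N=X_1\oplus\dots\oplus X_r}f_1(X_1)\cdots f_r(X_r).
\]
Indeed, submodules and decompositions are parametrized by varieties over $\Rep_d$, which can be stratified so that the tautological bundles are trivial.

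Let $N=N_1\oplus\dots\oplus N_t$ with the $N_i$ indecomposable. In a decomposition of $N$ into split submodules, each $N_i$ lies in one of the summands. By localization, the number $d_r(N)$ of ordered decompositions into $r$ nonzero submodules is the number of surjections $\{1,\dots,t\}\to\{1,\dots,r\}$. The identity $\log(1+(e^x-1))=x$ now gives
\[
\sum_{r=1}^n\frac{(-1)^{r-1}}r\,d_r(N)=\delta_{t,1}.
\]
Thus the indicator of indecomposability over $F$ is a counting function, and hence so is $f\ind N$. The same localization gives $f[N]=\sum_{N=X\oplus Y}f\ind X$. The remaining assertions follow from the definitions, because $E_t^{-1}$ is a polynomial in $E_t$ which does not depend on $F$.
\end{proof}

\begin{definition}
A collection $c=(c_F)$ with $c_F\in G(F)$ is \emph{negligible} if, for each counting function $f$, we have $f(c_F)=0$ for large $F$. We write $c\sim c'$ if $c-c'$ is negligible.
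\end{definition}

Negligible collections form a vector space, which is stable under all the operators of Lemma \ref{l.count}.

\subsection*{The vanishing theorem}

Let $Y$ be an affine variety over $k$ with an action of a finite group $\Gamma$. Write $\Tr(\gamma,Y)$ for the alternating trace of $\gamma$ on $H_c^*(Y,\mathbb Q_\ell)$, and put $\chi(Y)=\Tr(1,Y)$. We use three standard facts.
\begin{itemize}
\item[(a)] $\#Y(F)\equiv\chi(Y)\pmod\ell$ for large $F$. This follows from the Grothendieck trace formula, since the Frobenius eigenvalues are $\ell$-adic units.
\item[(b)] $\#\Gamma\cdot\chi(Y/\Gamma)=\sum_{\gamma\in\Gamma}\Tr(\gamma,Y)$.
\item[(c)] $\Tr(\gamma,Y)$ is an integer. If $\gamma=\gamma'\gamma''$ is the decomposition into powers of $\gamma$, with $\gamma'$ of order prime to $p$ and $\gamma''$ of $p$-power order, then $\Tr(\gamma,Y)=\Tr(\gamma'',Y^{\gamma'})$ \cite[Theorem 3.2 and Proposition 3.3]{DL}.
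\end{itemize}
In particular, if $\Gamma$ acts freely, only elements of $p$-power order can have nonzero trace.

A \emph{family} of modules over a variety is a vector bundle with a linear action of $A$.

\begin{proposition}\label{p.van}
Let $(N_b)$ be a family of nonzero modules of length at most $n$ over an $F_0$-variety $B$. If no $N_b$ with $b\in B(k)$ is balanced, then
\[
\sum_{b\in B(F)}\ind{N_b}\sim0 .
\]
The same holds if the terms are weighted by a linear combination of functions $b\mapsto\#B'_b(F)$, for morphisms $B'\to B$ of $F_0$-varieties.
\end{proposition}

\begin{proof}
The second assertion follows from the first by pulling the family back to $B'$. For the first, let $f$ be a counting function. By Lemma \ref{l.count} we may assume that $f$ vanishes on decomposable modules. We are free to enlarge $F_0$. By noetherian induction, it suffices to treat some nonempty open subset of $B$. So assume that $B$ is affine, smooth and geometrically irreducible, and that
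\[
f(N_b)=\sum_ic_i\,\#Y_{i,b}(F)
\]
for affine varieties $Y_i$ over $B$. By (a), we must show that $\sum_ic_i\chi(Y_i)=0$ in $\FF_\ell$.

Let $N_\eta$ be the generic fibre over $k(B)$, and let $t\le n$ be the number of its indecomposable summands over an algebraic closure of $k(B)$. An endomorphism has at most $t$ distinct eigenvalues, and it has exactly $t$ on a nonempty open subset of the endomorphism space. As $k(B)$ is infinite, some $\theta\in\End(N_\eta)$ has $t$ eigenvalues. Its generalized eigenspaces are absolutely indecomposable. They are defined over the separable closure, since an irreducible polynomial over a separably closed field has only one root. The Galois group permutes them through a subgroup $\Gamma$ of the symmetric group $S_t$. Note that $\ell\nmid\#\Gamma$.

After shrinking $B$ and enlarging $F_0$, we obtain an \'etale $\Gamma$-cover $\widetilde B\to B$ over which the family is a direct sum of subfamilies $N^1,\dots,N^t$ permuted by $\Gamma$. By constructibility, we may also assume that the geometric fibres of each $N^j$ are indecomposable, with constant dimension vector, top and socle. If a $p$-subgroup of $\Gamma$ permuted the $N^j$ transitively, then $t$ would be a power of $p$ and the $N_b$ would be balanced. So every $p$-subgroup $C\subseteq\Gamma$, including the trivial one, has at least two orbits.

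Put $\widetilde Y_i=Y_i\times_B\widetilde B$ and $\tau(\gamma)=\sum_ic_i\Tr(\gamma,\widetilde Y_i)\in\FF_\ell$. Let $C$ be a $p$-subgroup. The sums of the $N^j$ over the orbits of $C$ descend to a nontrivial decomposition of the family over $\widetilde B/C$. Hence the fibre at every $F$-point $b$ of $\widetilde B/C$ decomposes over $F$, and
\[
\sum_ic_i\,\#(\widetilde Y_i/C)(F)=\sum_{b\in(\widetilde B/C)(F)}f(N_b)=0 .
\]
By (a) and (b), $\sum_{\gamma\in C}\tau(\gamma)=0$. In particular $\tau(1)=0$. Comparing a nontrivial cyclic $p$-subgroup with its subgroup of index $p$, we see that the sum of $\tau$ over its generators is zero. So the sum of $\tau$ over all elements of $p$-power order is zero. On the other elements $\tau$ vanishes by (c), as $\Gamma$ acts freely on $\widetilde Y_i$. Now (b) gives $\#\Gamma\cdot\sum_ic_i\chi(Y_i)=0$, which finishes the proof.
\end{proof}

One cannot replace ``balanced'' by ``indecomposable'' in the proposition, even for the family of maximal submodules of an indecomposable module.

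\begin{example}\label{e.wild}
Let $p=2$, let $W$ be the space of quadratic forms in $x,y$, and put
\[
W_0=kx+ky,\qquad W_1=kx^2+ky^2,\qquad W_2=k(x^2+xy)+ky^2 .
\]
Let $M$ be the quiver representation with source $W^*$ and three sinks $W_0^*,W_1^*,W_2^*$. Two arrows go to $W_0^*$, dual to multiplication by $x$ and by $y$. One arrow goes to each of $W_1^*,W_2^*$, given by restriction. The part on $W^*$ and $W_0^*$ is the indecomposable Kronecker module of dimension $(3,2)$, and the other two maps are surjective. So $M$ is indecomposable.

The maximal submodules $K_w$ correspond to the points $w\in\mathbb P(W)$. If $w\in W_1\cup W_2$, then $K_w$ has a simple summand at one of the last two sinks. Otherwise the last two arrows are invertible on $K_w$, and $\End(K_w)$ is the coordinate ring of the zero scheme of $w$ in $\mathbb P^1$. This scheme is reduced, because $W_1$ consists of all squares. Thus every $K_w$ decomposes over $k$.

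Over $\FF_q$, however, $K_w$ is indecomposable exactly when $w$ is irreducible and not in $W_2$. The number of such $w$ is
\[
\frac{q(q-1)}2-\frac q2\equiv-\frac12\pmod\ell .
\]
Hence $\sum_w\ind{K_w}$ is not negligible. This $M$ is not a counterexample to the one-step assertion of the conjecture, since its quotient by a line in $W_1^*$ is indecomposable.
\end{example}

\section{Indecomposable subquotients}\label{s.proof}

\subsection*{Proof of Theorem \ref{t.step}}

We first reduce to $k=\overline{\FF}_p$. We may assume that $A$ is pointed and replace it by its image in $\End_k(M)$. This preserves the condition $\Ext^1_A(S,S)=0$. Then $A$ is spanned by at most $n^2$ upper triangular $n\times n$ matrices. For fixed $n$ and $p>0$, the theorem is a first order statement about their entries. All algebraically closed fields of characteristic $p$ are elementarily equivalent, so it suffices to treat $\overline{\FF}_p$. Likewise, if a module satisfying the hypothesis existed in characteristic zero, one of the same length would exist in all large characteristics, contradicting $p\mid n-1$.

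We now use the setting of Section \ref{s.mon}. The module $M$ is not local, since otherwise its maximal quotients would be indecomposable. Also $n\ge3$. If $\rr M$ is a maximal submodule, it is decomposable by hypothesis, and we enlarge $F_0$ so that it decomposes over $F_0$. (The formation of $\rr M$ commutes with extension of finite fields.) Put $s=s(M)$ and, over each $F$,
\[
\nu=D'\ind M=\sum_K\ind K,\qquad \nu'=D\ind M=\sum_T\ind{M/T}.
\]

A maximal submodule $K$ which is indecomposable over $F$ is not local, since otherwise it would remain local over $k$. It is not $M$-generated either, since otherwise it would equal $\rr M$. So Lemma \ref{l.phi} gives $\Phi a\nu=0$, and
\begin{equation}\label{e.nonzero}
\Phi a(\ind M+\nu)=-|M/\rr M|\neq0\qquad\text{for all }F .
\end{equation}
On the other hand, Proposition \ref{p.key} gives $\Phi a\Theta\ind M=\Phi Q_sD\Theta\ind M$. It follows that the three relations
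\begin{equation}\label{e.three}
\Theta\ind M\sim\ind M+\nu,\qquad D\nu\sim0,\qquad Q_s\nu'\sim0
\end{equation}
cannot all hold. Indeed, together they imply that for large $F$
\[
\Phi a(\ind M+\nu)=\Phi Q_s(\nu'+D\nu)=0,
\]
contrary to \eqref{e.nonzero}. We show that the failure of any part of the theorem implies \eqref{e.three}.

\medskip
\noindent\emph{Part (1).} Suppose that no maximal submodule or maximal quotient is balanced. Proposition \ref{p.van} gives $\nu\sim0$ and $\nu'\sim0$. Together with Lemma \ref{l.layers}, it also gives $\Theta_\sigma\ind M\sim0$ for every $\sigma\ne\sigma(M)$. Thus $\Theta\ind M\sim\ind M$, and \eqref{e.three} holds, a contradiction.

So some maximal submodule or quotient is balanced. It is decomposable, hence its dimension vector is divisible by $p$. This proves (1). In particular $p\nmid n-2$, so a balanced module of length $n-2$ is indecomposable.

\medskip
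Before treating (2) and (3), we record that
\begin{equation}\label{e.first}
\begin{gathered}
\text{if $M$ has no indecomposable submodule of length $n-2$,}\\
\text{then }\Theta\ind M\sim\ind M+\nu .
\end{gathered}
\end{equation}
Every maximal submodule contains $\soc M$. So $\Theta\ind M-\ind M-\nu$ is the sum of the $\Theta_\sigma\ind M$ with $\sum_i\sigma_i\le n-2$. Apply Lemma \ref{l.layers} twice to such a term. This expresses it as $\Theta_\sigma$ applied to a sum $\sum c(K,K')\ind{K'}$ over chains $K'\subset K\subset M$ with $|K|=n-1$ and $|K'|=n-2$. The weight $c$ is a constructible function on the variety of these chains. This sum is negligible by Proposition \ref{p.van}, which proves \eqref{e.first}.

\medskip
\noindent\emph{Part (2).} Suppose that $M$ has no indecomposable subquotient of length $n-2$. The first relation in \eqref{e.three} holds by \eqref{e.first}. The element $D\nu$ is the sum of the $\ind{K/T}$, weighted by the indicator that $K$ is indecomposable over $F$. This indicator is a counting function by Lemma \ref{l.count}. Hence the weighted form of Proposition \ref{p.van} gives $D\nu\sim0$.

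For the third relation, write $\nu'=\sum_t\nu'_t$ with $\nu'_t\in G_t$. Each $\nu'_t$ lies in $G^M$. As for $D\nu$, we get $D\nu'_t\sim0$. Next, apply Lemma \ref{l.layers} to the maximal quotients $L$ of $M$. It expresses $\Theta\nu'_t-\nu'_t$ as a sum of operators $\Theta_\sigma$ applied to weighted sums of terms $\ind{K'}$, where $K'$ is maximal in some $L$. The weights are constructible functions multiplied by the indicator that $L$ is indecomposable over $F$. Each $K'$ is a subquotient of length $n-2$, so $\Theta\nu'_t\sim\nu'_t$.

Now apply Proposition \ref{p.key} a second time, to $z=\nu'_t$. Since $P_s$ annihilates $G^M$, we obtain
\[
P_sa\nu'_t\sim P_sa\Theta\nu'_t=P_sQ_tD\Theta\nu'_t\sim P_sQ_tD\nu'_t\sim0 .
\]
Summing over $t$ and applying $E_s^{-1}P_s$ gives $Q_s\nu'\sim0$. Thus \eqref{e.three} holds, a contradiction.

\medskip
\noindent\emph{Part (3).} Assume $\Ext^1_A(S,S)=0$. We claim that $M$ cannot have both a balanced maximal submodule $K$ and a balanced maximal quotient $M/T$. Both would be decomposable, so all multiplicities in their socles would be divisible by $p$. Their dimension vectors would be divisible by $p$ as well, which forces $T\cong S$. But
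\[
\dim\Hom(S,M/T)=\dim\Hom(S,M)-1=\dim\Hom(S,K)-1,
\]
where the first equality uses $\Ext^1_A(S,S)=0$. This proves the claim.

The statement is invariant under $k$-duality, so we may assume that no maximal quotient is balanced. Then $\nu'\sim0$, which gives the third relation in \eqref{e.three}. Suppose that $M$ has no indecomposable submodule or quotient of length $n-2$. The first relation holds by \eqref{e.first}. By Proposition \ref{p.van}, both sums on the right side of Lemma \ref{l.comm} are negligible. Hence $D\nu\sim D'\nu'\sim0$, and \eqref{e.three} holds once more. This contradiction completes the proof. \qed

\subsection*{Proof of Theorem \ref{t.main}}

We use induction on $n$, the case $n=1$ being clear. If $M$ has an indecomposable submodule or quotient of length $n-1$, take it as $M_1$. Otherwise $p\mid n-1$ by Theorem \ref{t.step}(1), and we take for $M_1$ the module of length $n-2$ given by part (2), or by part (3) if the quiver has no loops. Then apply the induction hypothesis to $M_1$. \qed

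\begin{corollary}\label{c.large}
Let $X$ be an $A$-module of arbitrary dimension which is not a direct sum of copies of finitely many finite dimensional modules. Then $X$ has an indecomposable subquotient of every length $m\geq1$ not divisible by $p$.
\end{corollary}

\begin{proof}
By a theorem of Ringel \cite{R2}, such a module has indecomposable submodules of arbitrarily large finite length. Apply Theorem \ref{t.main} to one of length at least $m$.
\end{proof}

\subsection*{Questions}\leavevmode

\medskip
\noindent\textbf{Question 1.} Does any module satisfy the hypothesis of Theorem \ref{t.step}? A negative answer is equivalent to the accessibility conjecture over algebraically closed fields. Example \ref{e.wild} shows that the decomposability of all maximal submodules does not by itself eliminate the wild contribution.

\medskip
\noindent\textbf{Question 2.} Can the hypothesis $\Ext^1_A(S,S)=0$ be removed from Theorem \ref{t.step}(3)? It is used only to exclude that a maximal submodule and a maximal quotient are both balanced.

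\medskip
\noindent\textbf{Question 3.} Are the indecomposable modules over a pointed algebra accessible over every field with more than two elements?

\end{document}
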